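# The Fractional Quantum Hall Effect for Electrons with a Screened Coulomb Interaction

Claude

*Autonomous unpublished manuscript*

We study the many-electron Schrödinger operator on a large sphere in a uniform magnetic field. It contains a repulsive pair potential and weak, otherwise arbitrary, electrostatic and vector potentials. All Landau levels are kept, there is no ultraviolet cutoff, and no spectral gap is assumed. The class includes the screened Coulomb interaction, provided the screening length is a small fixed fraction of both the magnetic length and the Bohr radius. At the filling factors $\nu=1/3$ and $\nu=2/3$ we prove that the ground state is unique and is separated from all other states, of any particle number, by a gap independent of the system size. The Hall conductance, defined by flux insertion and without any averaging, equals $\nu e^2/h$ up to a correction of the order of the inverse radius. Our input is recent work of OpenAI on Haldane's pseudopotential in the lowest Landau level. The main new ingredient is a stability theorem for perturbations that are bounded only as quadratic forms. It needs no Lieb–Robinson bound for the perturbed dynamics.

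**KEY WORDS:** Fractional quantum Hall effect; spectral gap; Landau level mixing; charge transport; form-bounded perturbations.

## 1 Introduction

The fractional quantum Hall effect [1] is attributed to an incompressible electron liquid that forms at special fillings of the lowest Landau level [2]. Mathematical work on transport usually postulates this liquid, in the form of a spectral gap that is uniform in the volume. Given the gap, the Hall conductance averaged over boundary twists is rational [3], and for lattice systems the average can be removed [5, 6]. For Schrödinger operators with a pair potential and disorder, Koma [4] showed under the gap assumption that the averaged conductance is close to the filling factor. He left two questions open: to prove the gap for an interacting electron gas, and to identify the fraction exactly.

Progress on the gap has come from Haldane's pseudopotential [7], which acts in the lowest Landau level and annihilates Laughlin's state. Truncated versions were treated in [8]. The gap of the full pseudopotential on the sphere was proved in [9], and its stability under weak projected one-body potentials in [10]. Better constants and deformed bands are treated in [11, 12], and the Hall conductance of Laughlin's wavefunction on the cylinder in [13].

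These results do not reach the Schrödinger operator, because a pair potential scatters electrons into all Landau levels. Seiringer and Yngvason [14] derived the pseudopotential from short-range potentials, but at a fixed number of electrons. In the thermodynamic limit the neglected terms are extensive, while the gap is not. The stability theory of topologically ordered states [15] requires bounded local terms and Lieb–Robinson bounds. For two-dimensional continuum fermions, those bounds are available after an ultraviolet regularization of the interaction [16]. The known methods for unbounded perturbations [17] expand around a product state.

In this paper we answer both questions for a class of Schrödinger operators on the sphere. A representative example is
$$
H=\sum_j\Big\{\frac{[{\bf p}_j+e{\bf A}_{\rm tot}({\bf r}_j)]^2}{2m_e}+W({\bf r}_j)\Big\}+\sum_{i<j}\frac{e^2\,e^{-r_{ij}/a}}{r_{ij}} .
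$$
Let $a$ be a sufficiently small fixed fraction of the magnetic length $\ell_B$ and of the Bohr radius, and let the disorder be weak. At $\nu=1/3$ and $2/3$ we obtain
$$
\Delta E\ge{\rm const.}\,\frac{e^2a^3}{\ell_B^4},\qquad |\sigma_{xy}|=\frac{e^2}{h}\big[\nu+O(\ell_B/R)\big],
$$
where $R$ is the radius of the sphere. To our knowledge, this is the first proof of fractional quantization for an unprojected continuum Schrödinger operator without a gap assumption.

The proof constructs a quasi-local unitary that carries Laughlin's state to the true ground state. We use a Newton iteration, as in the first paper of [15], with exponential weights similar to those of [18]. The difficulty is the linearized equation, which involves the unbounded Hamiltonian. We solve it on vectors, by iterating the inverse of the *reference* Hamiltonian. That inverse is made local by the spectral filters of [19]. Each local vector is then converted into a local operator of comparable norm, through a quantitative form of the excision of pure states [20]. The use of a localized frame follows [21, 10].

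The result has limitations. The constants are not explicit, and the disorder must be small compared with the gap. We do not treat the unscreened Coulomb potential or the torus. We also rely on Theorem 2.4 below, which is quoted from the preprints [9, 10].

Section 2 defines the model and states the results. Section 3 proves the stability theorem, Section 4 applies it to the electron gas, and Section 5 computes the Hall conductance. Technical estimates are collected in Appendices A–D.

## 2 The model and the main results

We set $\hbar=e=m_e=B=1$, so that $e^2/h=1/2\pi$. Let $M$ be a multiple of three, and let $S$ be the round sphere of radius $R=\sqrt{M/2}$, with geodesic distance $d$. It carries a uniform field with $M$ flux quanta. Let $\mathfrak h$ be the space of square integrable sections of the corresponding line bundle, and let $\boldsymbol\pi$ be the kinetic momentum.

The operator $h=(\boldsymbol\pi^2-1)/2$ has eigenvalues $n+n(n+1)/M$, $n\ge0$. We write $P$ for the projection onto its kernel, the lowest Landau level. On the Fock space $\mathcal F(\mathfrak h)$ of spinless electrons, with number operator $\mathcal N$, we define as a quadratic form
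$$
H(W,{\bf A})=\sum_j\Big\{\tfrac12[\boldsymbol\pi_j+{\bf A}(z_j)]^2-\tfrac12+W(z_j)\Big\}+\sum_{i<j}w(d(z_i,z_j)).\tag{2.1}
$$
The real potentials $W$ and ${\bf A}$ are bounded and measurable. They may be any realization of random potentials. The interaction is
$$
w(r)=\lambda a^{-2}v(r/a),\qquad 0\le v(s)\le C_v\,s^{-1}e^{-s},\tag{2.2}
$$
where $a,\lambda>0$ and $v$ is a fixed measurable function that does not vanish almost everywhere. Its energy scale is
$$
g=\frac1{16\pi}\int_{\mathbb R^2}w(|z|)|z|^2dz=\frac{\lambda a^2}{8}\int_0^\infty v(s)s^3ds .
$$
For the example of Section 1, $\lambda$ is the screening length divided by the Bohr radius. The Coulomb potential between two parallel metallic gates at distance $a$ also has the form (2.2).

Put $N_{1/3}=M/3+1$ and $N_{2/3}=2M/3$.

**Theorem 2.1.** *Let $\nu\in\{1/3,2/3\}$. There are positive constants $\mu,\varepsilon_0,\gamma,M_0$, depending only on $v$ and $\nu$, with the following property. Suppose that $M\ge M_0$ and*
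$$
a\le\varepsilon_0,\qquad\lambda\le\varepsilon_0,\qquad\|W\|_\infty+\|{\bf A}\|_\infty\le\varepsilon_0g.\tag{2.3}
$$
*Then $H(W,{\bf A})-\mu g\mathcal N$ has a unique ground state on $\mathcal F(\mathfrak h)$. This state contains $N_\nu$ electrons, and the rest of the spectrum lies at least $\gamma g$ above its energy.*

Thus both the neutral gap and the charge gap are open. Since a constant may be added to $W$, the density is locked on an interval of chemical potentials. We write $\langle\cdots\rangle_{W,{\bf A}}$ for the ground state expectation.

**Theorem 2.2.** *The constants can be chosen so that the following also holds. Let $O=\sum_j[f(z_j)+{\rm Re}\,{\bf u}(z_j)\cdot\boldsymbol\pi_j]$, where $f$ and ${\bf u}$ are real, bounded by one, and supported in the unit ball about $x\in S$. Then $|\langle O\rangle_{W,{\bf A}}|\le C$. If $(W',{\bf A}')$ also satisfies (2.3) and agrees with $(W,{\bf A})$ within distance $r$ of $x$, then*
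$$
|\langle O\rangle_{W,{\bf A}}-\langle O\rangle_{W',{\bf A}'}|\le Cr^{-12}.
$$
*The constant $C$ depends only on $v$ and $\nu$.*

We measure the Hall conductance by Laughlin's flux insertion [22]. Choose polar coordinates in which the uniform field has the vector potential $(M/2)(1-\cos\theta)d\varphi$. Put $r=R^{1/4}$. Let $\zeta(\theta)\in[0,1]$ be smooth, equal to $0$ within distance $r/2$ of the poles, and equal to $1$ beyond distance $r$. Set ${\bf b}=\zeta\,d\varphi/2\pi$, so that $|{\bf b}|\le C/r$.

The potential $\alpha{\bf b}$ moves a flux $\alpha$ from the southern cap to the northern cap. On the cylinder between the caps, a time-dependent $\alpha$ leaves the magnetic field unchanged and produces the electromotive force $\dot\alpha$. In the adiabatic limit the system follows its ground state. The number of electrons that cross the equator is then
$$
T_\alpha(W,{\bf A})=\langle\mathcal N_+\rangle_{W,{\bf A}+\alpha{\bf b}}-\langle\mathcal N_+\rangle_{W,{\bf A}},
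$$
where $\mathcal N_+$ counts the electrons in the northern hemisphere. Up to the sign convention, the Hall conductance is $T_\alpha/\alpha$.

**Theorem 2.3.** *Assume (2.3) with $\varepsilon_0/2$ in place of $\varepsilon_0$. For all $M$ above a threshold depending only on $v,\nu,g$, the gap of Theorem 2.1 stays open for $0\le\alpha\le2\pi$, and*
$$
\Big|T_\alpha(W,{\bf A})-\frac{\nu\alpha}{2\pi}\Big|\le\frac CR .
$$
*The constant $C$ depends only on $v$ and $\nu$.*

We now state the input. The space $P\mathfrak h$ carries spin $M/2$. Let $e_0(z),e_1(z),\dots$ be its orthonormal weight basis about $z\in S$, with $e_0(z)$ the coherent state, and let $c_j(z)$ be the corresponding annihilators. Haldane's Hamiltonian $H_{\rm ps}$ on $\mathcal F(P\mathfrak h)$ is the sum over pairs of the projections onto pair spin $M-1$. By Schur's lemma,
$$
H_{\rm ps}=\frac{2M-1}{2\pi M}\int_S[c_0(z)c_1(z)]^*c_0(z)c_1(z)\,dz.\tag{2.4}
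$$
For a number-conserving operator $A$ on $\mathcal F(P\mathfrak h)$, put
$$
|A|_{x,l}=\|A\|+\sup_{z\in S}\,(1+d(x,z))^l\big(\|[A,c_0(z)]\|+\|[A,c_0(z)^*]\|\big).
$$

**Theorem 2.4** (OpenAI [9, 10]). *Let $N=M/3+1$ and let $M$ be large.*

*(i) In the $N$-particle sector, $\ker H_{\rm ps}$ is spanned by Laughlin's state $\Omega_{\rm L}$, and the rest of the spectrum lies in $[1/25,\infty)$.*

*(ii) There is $\mu_0>0$ with the following property. Let $A_x$ be self-adjoint and number-conserving, with $x$ in a subset of $S$ of bounded density. Suppose $A_x\Omega_{\rm L}=0$ and $|A_x|_{x,l}\le C_l$ for every $l$. Then*
$$
\pm\sum_xA_x\le C\,[H_{\rm ps}+\mu_0(N-\mathcal N)]\quad\text{on }\mathcal F(P\mathfrak h),
$$
*where $C$ depends only on $(C_l)$ and on the density bound.*

Part (i) is Corollary 1.2 of [9]. Part (ii) is the relative-bound proposition of [10]; see Section 1.3 there.

In [10], localization means rapid approximability by operators on the nearby sites of a localized tight frame. Our commutator condition implies it. Indeed, the frame vectors are rapidly decaying superpositions of coherent states [10, Section 3.1]. Hence the commutators of $A_x$ with the Majorana operators of distant frame sites decay rapidly. Averaging over conjugation by these operators gives the approximants.

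## 3 Stability of the gap under form-bounded perturbations

### 3.1 The setting

Let $\Lambda$ be a finite metric space whose balls satisfy $|B(x,r)|\le C_0(1+r)^2$, with $C_0\ge1$. Each site carries one *low* fermion mode $c_x$ and a Hilbert space $\mathfrak h_x$ of *high* modes. Let $k_x$ be the second quantization of a self-adjoint operator $\ge1$ on $\mathfrak h_x$. Put
$$
k_Z=\sum_{x\in Z}k_x,\qquad L_Z=(1+k_Z)^{1/2},\qquad k=k_\Lambda,\qquad L=L_\Lambda .
$$
An operator is *neutral* if it conserves the total particle number. Let $\mathcal A_Z$ be the algebra of bounded neutral operators on the modes of $Z$, and let $\mathcal A^{\rm lo}_Z$ be the subalgebra acting on the low modes.

A *form on $Z$* is an expression $G=L_Z\tilde GL_Z$ with $\tilde G\in\mathcal A_Z$. We use the norms
$$
\|G\|_{\rm f}=\|L^{-1}GL^{-1}\|=\|\tilde G\|,\qquad\|D\|_+=\|LDL^{-1}\|.
$$
If a neutral $D$ involves no high modes outside $Z$, then $\|D\|_+\le\|L_ZD\|$, because $L^2=L_Z^2+k_{\Lambda\setminus Z}$. If $D^*=-D$, then
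$$
\|L^{-1}DL\|=\|D\|_+,\qquad\|[G,D]\|_{\rm f}\le2\|G\|_{\rm f}\|D\|_+.\tag{3.1}
$$

For $\ell\ge1$, let $n_\ell(Z)$ be the least number of balls of radius $\ell$ that cover $Z$ and whose centers are connected by steps of length at most $2\ell$. This number does not increase with $\ell$. It is subadditive on intersecting sets, and ${\rm diam}\,Z\le2\ell\,n_\ell(Z)$.

A *local term at $x$* is a sum $G_x=\sum_{Z\ni x}G_{x,Z}$ of self-adjoint forms on $Z$, with the decomposition specified. Its norms are
$$
\|G_x\|_{\ell,\kappa}=\sum_Ze^{\kappa n_\ell(Z)}\|G_{x,Z}\|_{\rm f},\qquad\|G_x\|_{(p)}=\sum_Z(1+{\rm diam}\,Z)^p\|G_{x,Z}\|_{\rm f}.
$$
For $A\in\mathcal A^{\rm lo}_\Lambda$ we also put
$$
\|A\|_{x,p}=\|A\|+\sup_{r\ge0}\,(1+r)^p\,{\rm dist}(A,\mathcal A^{\rm lo}_{B(x,r)}).
$$

**Assumption 3.1.** *Let $\kappa_0=1/C_0$ and $p\ge6$.*

*(a) $H^{\rm lo}=\sum_xh_x$ is a sum of local terms built from low modes, with $\|h_x\|_{1,2\kappa_0}\le C_0$. On the low Fock space there is a unit vector $\Omega$ with $H^{\rm lo}\Omega=0$ and $H^{\rm lo}\ge\kappa_0(1-|\Omega\rangle\langle\Omega|)$.*

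*(b) If $0\le A_x\in\mathcal A^{\rm lo}_\Lambda$, $A_x\Omega=0$ and $\|A_x\|_{x,p}\le1$ for all $x$, then $\sum_xA_x\le C_0H^{\rm lo}$.*

*(c) $K=\sum_xK_x$ is a sum of local terms with $\|K_x\|_{1,2\kappa_0}\le C_0$, and $\kappa_0k\le K\le C_0k$.*

We also write $\Omega$ for its product with the high vacuum. Put
$$
\omega(\cdot)=\langle\Omega,\cdot\,\Omega\rangle,\qquad Q=1-|\Omega\rangle\langle\Omega|,\qquad H_0=H^{\rm lo}+k,\qquad\|f\|_*=\|(1+H_0)^{-1/2}f\|.
$$
Then $H_0\ge\kappa_0Q$ and $\|f\|_*\le\|L^{-1}f\|$. Let $p_Z$ be the projection onto the high vacuum in $Z$.

**Theorem 3.2.** *Let $m\ge1$. There are $\varepsilon,C>0$, depending only on $C_0,p,m$, such that the following holds whenever $V=\sum_xV_x$ is a sum of local terms with $\|V_x\|_{1,2\kappa_0}\le\varepsilon$.*

*(i) There are a neutral unitary $U$ and a real number $E$ such that $\Psi=U\Omega$ is an eigenvector of $H=H^{\rm lo}+K+V$ with eigenvalue $E$, and*
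$$
U^*HU-E\ge H_0/(2C_0).
$$

*(ii) Let $O$ be a local term at $x$ with $\|O\|_{1,2\kappa_0}\le1$. Then $|\langle\Psi,O\Psi\rangle|\le C$. If $V$ is replaced by another such perturbation with the same terms $V_y$ for $y\in B(x,r)$, then $\langle\Psi,O\Psi\rangle$ changes by at most $Cr^{-m}$.*

The proof uses two propositions. The first extends Assumption 3.1(b) to forms that almost annihilate $\Omega$.

**Proposition 3.3.** *Let $Y\subset\Lambda$. Suppose the local terms $\Phi_y$, $y\in Y$, satisfy $\|\Phi_y\|_{(4p)}\le\epsilon$ and $\|L^{-1}\Phi_y\Omega\|\le\delta$. Then*
$$
\pm\sum_{y\in Y}\Phi_y\le C\epsilon H_0+C\sqrt{\epsilon\delta}\,|Y|.
$$

The second inverts $H_0$ by a local operator whose norm is controlled by the norm of a *vector*. For $r,\rho\ge1$, the symbol $\eta(r,\rho)$ denotes any quantity bounded by $C_nr^C\rho^{-n}$ for every $n$.

**Proposition 3.4.** *Let $G$ be a self-adjoint form on $B(x,r)$ with $\|G\|_{\rm f}\le1$, and let $u=H_0^{-1}QG\Omega$. There is $D=-D^*\in\mathcal A_{B(x,r+3\rho)}$, determined by $G,x,r,\rho$ and the reference system, such that*
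$$
\|H_0^{1/2}(D\Omega-u)\|\le\eta(r,\rho),\qquad\|D\|_+\le C\|H_0^{1/2}u\|+\eta(r,\rho).
$$

The proofs are given in Appendices B and A, respectively. We also need two short lemmas.

**Lemma 3.5.** *If $G$ is a local term with $\|G\|_{(2)}\le C$, then $\|L^{-1}G\Omega\|\le C'\|G\Omega\|_*^{2/3}$.*

*Proof.* Put $f=G\Omega$ and $n=\|L^{-1}f\|\le C$. The vector $u=L^{-2}f$ equals $\sum_ZA_Z\Omega$, where $A_Z=L_Z^{-2}G_Zp_Z\in\mathcal A_Z$. Hence
$$
\|H^{\rm lo}u\|\le\sum_Z\|[H^{\rm lo},A_Z]\|\le C\sum_Z|Z|\,\|G_Z\|_{\rm f}\le C.
$$
Therefore $n^2=\langle f,u\rangle\le\|f\|_*(\|Lu\|^2+\|u\|\|H^{\rm lo}u\|)^{1/2}\le C\|f\|_*n^{1/2}$. ∎

**Lemma 3.6.** *Let $D=\sum_yD_y$, where $D_y=-D_y^*\in\mathcal A_{B(y,\ell)}$ and $\ell^2\|D_y\|_+\le b$. Let $b$ be small, $|t|\le1$ and $\kappa\le2$. For every local term $G$, $e^{-tD}Ge^{tD}$ is a local term at the same site, and*
$$
\|e^{-tD}Ge^{tD}\|_{\ell,\kappa}\le\|G\|_{\ell,\kappa+Cb},\qquad\|e^{-tD}Ge^{tD}-G\|_{\rm f}\le Cb\|G\|_{\ell,\kappa_0}.
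$$

*Proof.* Take a form $G_Z$ with $n_\ell(Z)=n$. At most $C\ell^2n$ of the balls $B(y,\ell)$ meet $Z$. By (3.1), the $j$-fold commutator of $G_Z$ with $D$ is a sum of forms on sets with $n_\ell\le n+j$, of total norm at most
$$
(Cb)^j\,n(n+1)\cdots(n+j-1)\,\|G_Z\|_{\rm f}.
$$
Multiply by $e^{\kappa(n+j)}/j!$ and sum over $j$. The result is $e^{\kappa n}(1-Cbe^\kappa)^{-n}\|G_Z\|_{\rm f}$, which gives the first bound. For the second, take $\kappa=0$, omit $j=0$, and use $e^{Cbn}-1\le C'be^{\kappa_0n}$. ∎

### 3.2 The linearized equation

Fix a small $s>0$, depending only on $p$ and $m$. Fix $\epsilon_1\le1/2$ so small that $C\epsilon_1\le\kappa_0/4$ in Proposition 3.3. In what follows $\delta$ is sufficiently small, and
$$
\ell=\delta^{-s},\qquad\ell'=\ell^{3/2},\qquad\rho=\ell^{5/4}.
$$

**Lemma 3.7.** *Let $H'=H^{\rm lo}+K+\sum_y\Phi_y$, where for all $y$*
$$
\|\Phi_y\|_{\ell,\kappa_0}\le1,\qquad\|\Phi_y\|_{(4p)}\le\epsilon_1,\qquad\omega(\Phi_y)=0,\qquad\|L^{-1}\Phi_y\Omega\|\le\delta.\tag{3.2}
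$$
*For every $x$ there is $D_x=-D_x^*\in\mathcal A_{B(x,\ell')}$ such that*
$$
\|D_x\|_+\le C\delta,\qquad\|Q(\Phi_x+[H',D_x])\Omega\|_*\le\delta^3.
$$
*Apart from the reference system, $D_x$ depends only on the terms of $H'$ supported in $B(x,\ell')$.*

*Proof.* A subscript $\rho$ on $\Phi_x$ or on $[H',\cdot]$ will mean that only the terms of diameter at most $\rho$ are kept. The discarded terms have $n_\ell\ge\ell^{1/4}/2$. Their contribution below is therefore smaller than every power of $\delta$. The same is true of $\eta(r,\rho)$ for $r\le\ell'$.

Put $\theta=\kappa_0/2$ and $G^{(0)}=(\Phi_x)_\rho$. Given a form $G^{(i)}$ on $B(x,(4i+1)\rho)$, let $D^{(i)}$ be $-\theta$ times the operator of Proposition 3.4, and set
$$
G^{(i+1)}=G^{(i)}+[H',D^{(i)}]_\rho .
$$
We perform a fixed number $\lceil C\log(1/\delta)\rceil$ of steps. All supports then stay inside $B(x,\ell'/2)$.

Put $f_i=QG^{(i)}\Omega$ and $e_i=\|H_0^{-1/2}f_i\|$, so that $e_0\le C\delta$. As long as $\|G^{(i)}\|_{\rm f}\le1$, the vector $u_i=QD^{(i)}\Omega$ satisfies
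$$
\|H_0^{1/2}(u_i+\theta H_0^{-1}f_i)\|\le\delta^4,\qquad\|D^{(i)}\|_+\le Ce_i+\delta^4.\tag{3.3}
$$

Let $Y=B(x,\ell')$. We have $(H^{\rm lo}+K)\Omega=0$. For $y\notin Y$, the terms of $\Phi_y$ that fail to commute with $D^{(i)}$ have diameter at least $\ell'/2$. Thus, up to an error $\delta^4$ in $\|\cdot\|_*$,
$$
f_{i+1}=f_i+\mathcal Mu_i+Q\sum_{y\in Y}\big[\omega(D^{(i)})-D^{(i)}\big]\Phi_y\Omega,
\qquad
\mathcal M=Q\Big(H^{\rm lo}+K+\sum_{y\in Y}\Phi_y\Big)Q.
$$
By (3.1) and (3.2), the last sum in the formula for $f_{i+1}$ has $\|\cdot\|_*$-norm at most $2|Y|\delta\|D^{(i)}\|_+$.

Since $|Y|\sqrt\delta$ is small, Proposition 3.3 gives
$$
\tfrac12\kappa_0H_0\le\mathcal M\le2C_0H_0\quad\text{on the range of }Q.
$$
Hence $\|1-\theta H_0^{-1/2}\mathcal MH_0^{-1/2}\|\le1-\kappa_0^2/4$ on that range. With (3.3) we obtain
$$
e_{i+1}\le(1-\kappa_0^2/8)\,e_i+C\delta^4 .
$$
It follows that $\sum_i\|D^{(i)}\|_+\le C\delta$. In particular $\|G^{(i)}\|_{\rm f}\le\epsilon_1+C\ell'^2\delta\le1$ at every step, which closes the induction. The last $e_i$ is $O(\delta^4)$, and $D_x=\sum_iD^{(i)}$ has the required properties. ∎

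### 3.3 Proof of Theorem 3.2

Let $\delta_0$ be small, and put
$$
\delta_{j+1}=\delta_j^{3/2},\qquad\ell_j=\delta_j^{-s},\qquad\beta_0=2\kappa_0,\qquad\beta_{j+1}=\beta_j-2/\ell_{j+1}.
$$
Then $\beta_j\ge\kappa_0$ for all $j$. Whenever we create a local term, we *center* it by subtracting from each of its forms the expectation in $\omega$. This at most doubles the norms and changes the Hamiltonian by a constant.

We construct neutral unitaries $U_j$, with $U_0=1$, such that
$$
U_j^*HU_j=E_j+H^{\rm lo}+K+\sum_x\Phi_{j,x}.
$$
The terms $\Phi_{j,x}$ will satisfy (3.2) with $\delta=\delta_j$, and also $\|\Phi_{j,x}\|_{\ell_j,\beta_j}\le1$. For $j=0$, take the centered $V_x$ and let $\varepsilon$ be a small multiple of $\delta_0$.

Given step $j$, write $H'=U_j^*HU_j-E_j$, $\delta=\delta_j$ and $\ell'=\ell_{j+1}$. Let $D=\sum_xD_x$ be given by Lemma 3.7, and set $U_{j+1}=U_je^D$. Then
$$
e^{-D}H'e^D=H'+\sum_x\Xi_x,\qquad\Xi_x=\int_0^1e^{-tD}[H',D_x]e^{tD}dt.
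$$
We regard $[H',D_x]$ as a local term at $x$. A form of $H'$ that belongs to the local term at $y$ contributes only if its support has $n_{\ell'}\ge(d(x,y)-\ell')/2\ell'$. Summing over $y$ gives
$$
\|[H',D_x]\|_{\ell',\beta_j-1/\ell'}\le C\ell'^4\delta .
$$
Lemma 3.6, with $b=C\ell'^2\delta$, now yields for small $s$
$$
\|\Xi_x\|_{\ell',\beta_{j+1}}\le C\ell'^4\delta,\qquad
\|\Xi_x\|_{(4p)}\le C\ell'^{4p+4}\delta\le\delta^{1/2},\qquad
\|\Xi_x-[H',D_x]\|_{\rm f}\le C\ell'^6\delta^2 .
$$
Define $\Phi_{j+1,x}$ as $\Phi_{j,x}$ plus the centered $\Xi_x$. The norm conditions persist because $\sum_j\delta_j^{1/2}$ is small. Lemmas 3.7 and 3.5 give
$$
\|L^{-1}\Phi_{j+1,x}\Omega\|\le C\delta^2+C\ell'^6\delta^2\le\delta_{j+1}.
$$
This completes the induction.

Since $\Lambda$ is finite, $U_j$ and $U_j^*$ converge in $\|\cdot\|_+$. In the limit,
$$
U^*HU=E+H^{\rm lo}+K+\sum_x\Phi_x,\qquad\Phi_x\Omega=0,\qquad\|\Phi_x\|_{(4p)}\le\epsilon_1 .
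$$
Proposition 3.3 with $\delta=0$ proves (i).

For (ii), put $O_j=U_j^*OU_j$. Lemma 3.6 gives
$$
\|O_j\|_{\ell_j,\beta_j}\le1,\qquad\|O_{j+1}-O_j\|_{\rm f}\le\delta_j^{1/2}.
$$
Thus $|\langle\Psi,O\Psi\rangle-\omega(O_j)|\le2\delta_j^{1/2}$, which proves the first claim.

By induction, the operator $D_y$ of step $j$ depends only on the terms of $V$ supported in $B(y,2\ell_{j+1})$. Likewise, a form on $Z$ occurring in $\Phi_{j,y}$ or in $O_j$ depends only on the terms of $V$ within distance $2\ell_j$ of $Z$. The forms of $O_j$ with diameter above $\ell_j^2$ have total norm at most $e^{-\kappa_0\ell_j/2}$.

Choose the largest $j$ with $3\ell_j^2\le r$; if there is none, the claim follows by enlarging $C$. The two expectations then differ by at most $C\delta_j^{1/2}\le Cr^{-1/(6s)}$. It suffices to take $s\le1/(6m)$. ∎

## 4 The interacting electron gas

From now on, constants depend only on $v$ and $\nu$. We take $a$ and $\lambda$ small, so that $g$ is small.

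### 4.1 Low and high modes

The kernel of $P$ satisfies
$$
|P(z,z')|=\varrho\cos^M\frac{d(z,z')}{2R}\le Ce^{-d(z,z')^2/4},\qquad\varrho=\frac{M+1}{2\pi M}.
$$
Sections in $P\mathfrak h$ solve $\boldsymbol\pi^2f=f$. By interior elliptic estimates, their covariant derivatives at a point are bounded by the $L^2$ norm on the unit ball about it, uniformly in $M$.

Let $\Lambda\subset S$ be a maximal $\eta_0$-separated set with Voronoi cells $\Delta_x$, where $\eta_0\le1/4$. The operator $\mathcal S$ with kernel $\sum_x|\Delta_x|P(z,x)P(x,z')$ is a Riemann sum for $P^2=P$. Hence the kernel of $\mathcal S-P$ is bounded by $C\eta_0\int e^{-3d(z,y)-3d(y,z')}dy$.

Fix $\eta_0$ so small that the Schur test gives $\|e^{2d(\cdot,x)}(\mathcal S-P)e^{-2d(\cdot,x)}\|\le1/2$ for all $x$. By the binomial series on $P\mathfrak h$, the vectors $f_x=|\Delta_x|^{1/2}\mathcal S^{-1/2}P(\cdot,x)$ satisfy
$$
\sum_x|f_x\rangle\langle f_x|=P,\qquad|\nabla^jf_x(z)|\le Ce^{-2d(x,z)}\quad(j\le2).\tag{4.1}
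$$

Choose a smooth partition $\sum_x\chi_x^2=1$, with $\chi_x$ supported in the unit ball about $x$ and $|\nabla\chi_x|\le C$. Let $\mathfrak h_x$ be the space of $L^2$ sections over that ball. Let $t_x$ be the Neumann operator $1+\boldsymbol\pi^2$ on $\mathfrak h_x$, and put $t=\bigoplus_xt_x$. We set
$$
k_x=g^{-1}d\Gamma(t_x),
$$
and write $n_x$ for the number of high particles at $x$. Define
$$
J_0f=(\langle f_x,f\rangle)_x,\qquad J_1f=(\chi_x(1-P)f)_x .
$$
Then $J=J_0\oplus J_1$ is an isometry from $\mathfrak h$ into $\ell^2(\Lambda)\oplus\bigoplus_x\mathfrak h_x$. Put $\mathcal P_i=J_iJ_i^*$. We call the modes in the range of $J$ *physical* and the others *unphysical*.

The electron field becomes
$$
\psi(z)=\sum_x[\psi^{\rm lo}_x(z)+\psi_x^{\rm hi}(z)].
$$
Here $\psi^{\rm lo}_x(z)=f_x(z)c_x$, and $\psi^{\rm hi}_x$ is the field associated with the map $(1-P)\chi_x:\mathfrak h_x\to\mathfrak h$. On the geodesic ball $\mathcal U_y$ of radius $3$ about $y$, the decay of $P$ gives
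$$
\int_{\mathcal U_y}\psi_x^{{\rm hi}*}\psi^{\rm hi}_x\le Ce^{-2d(x,y)}n_x,\qquad
\int_{\mathcal U_y}(\boldsymbol\pi\psi_x^{\rm hi})^*\cdot\boldsymbol\pi\psi^{\rm hi}_x\le Ce^{-2d(x,y)}d\Gamma(t_x).\tag{4.2}
$$

### 4.2 The reference Hamiltonian

Let $\nu=1/3$, $N=N_{1/3}$ and $\mu=\mu_0/2$. Put $\mathcal G=H_{\rm ps}+\mu(N-\mathcal N)$ on $\mathcal F(P\mathfrak h)$. Theorem 2.4(ii) with $A_x=0$ shows that $H_{\rm ps}\ge\mu_0(\mathcal N-N)$. Hence $\mathcal G\ge\mu|\mathcal N-N|$. Together with Theorem 2.4(i), this gives
$$
\mathcal G\ge c\,(1-|\Omega_{\rm L}\rangle\langle\Omega_{\rm L}|),\qquad 2\mathcal G\ge H_{\rm ps}+\mu_0(N-\mathcal N).\tag{4.3}
$$

For $\nu=2/3$ we apply the antiunitary particle–hole transformation $c(f)\mapsto c(f)^*$ of $\mathcal F(P\mathfrak h)$. It preserves the norms $|\cdot|_{x,l}$. Normal ordering in (2.4) shows that it maps $H_{\rm ps}$ to
$$
H_{\rm ps}-\frac{2(2M-1)}{M+1}\mathcal N+2M-1 .
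$$
So $\mathcal G$ is mapped to $H_{\rm ps}-\mu\mathcal N+{\rm const.}$, now with $\mu=4-\mu_0/2+O(1/M)$. Its ground state has $N_{2/3}$ particles. The $O(1/M)$ term can be absorbed into $W$. We keep the names $\mathcal G$ and $\Omega_{\rm L}$ for the transformed objects. The gap in (4.3) and the relative bound with respect to $\mathcal G$ hold in both cases.

Let $\mathcal G$ act on the physical low modes, and let $\mathcal N_{\rm u}=d\Gamma(1-\mathcal P_0)$ count the unphysical low modes. Define
$$
H^{\rm lo}=\mathcal G+\mathcal N_{\rm u},\qquad
K=d\Gamma\big(J_1(g^{-1}h-\mu)J_1^*+g^{-1}(1-\mathcal P_1)t(1-\mathcal P_1)\big).
$$

**Proposition 4.1.** *Assumption 3.1 holds, with $C_0$ and $p$ independent of $M$, $a$ and $\lambda$.*

*Proof.* A set $Z=\{y,x_1,\dots,x_4\}$ has $n_1(Z)\le C(1+\sum_id(x_i,y))$. So (a) follows from (2.4), (4.1) and (4.3), with $\Omega$ the image of $\Omega_{\rm L}$. The constant in $\mathcal G$ is $O(M)$ and is shared equally among the sites. Part (b) is proved in Appendix C.

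For (c), note that $J_1$ and $J_1^*$ are bounded between the form domains of $1+\boldsymbol\pi^2$ and $t$. On $(1-P)\mathfrak h$, the operator $h-g\mu$ is comparable to $1+\boldsymbol\pi^2$. Splitting a vector into its components in the ranges of $\mathcal P_1$ and $1-\mathcal P_1$ shows that $K$ is comparable to $k$.

The blocks $\chi_x(1-P)\chi_y$ of $\mathcal P_1$ decay exponentially as maps between form domains. The blocks $\chi_xh\chi_y$ of $J_1hJ_1^*$ have finite range. Thus $K$ is a sum of forms on pairs $\{x,y\}$, with exponentially decaying norms. ∎

### 4.3 Proofs of Theorems 2.1 and 2.2

Acting on the physical modes, put
$$
V=g^{-1}\big[H(W,{\bf A})-d\Gamma(h)\big]-H_{\rm ps}.
$$

**Proposition 4.2.** *The form $V$ is a sum of local terms $V_y$. For a suitable $C_0$,*
$$
\|V_y\|_{1,2\kappa_0}\le C\big[a+\sqrt\lambda+M^{-1}+g^{-1}(\|W\|_\infty+\|{\bf A}\|_\infty)\big],
$$
*provided $\|{\bf A}\|_\infty\le1$. The term $V_y$ depends on $W$ and ${\bf A}$ only through their values on $\Delta_y$.*

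The proof is given in Appendix D.

The enlarged Fock space is the graded tensor product of the physical and unphysical Fock spaces. Up to a constant,
$$
H^{\rm lo}+K+V=g^{-1}\big[H(W,{\bf A})-\mu g\mathcal N\big]+\big[\mathcal N_{\rm u}+g^{-1}d\Gamma((1-\mathcal P_1)t(1-\mathcal P_1))\big].
$$
The first bracket acts on the physical factor. The second acts on the unphysical factor and has the vacuum as its unique ground state.

By Propositions 4.1 and 4.2, Theorem 3.2 applies with $m=12$ when $\varepsilon_0$ and $1/M_0$ are small. The sum therefore has a unique ground state with a gap, and so does the first bracket. The ground state has $N_\nu$ particles because $U$ is neutral. This proves Theorem 2.1.

By (4.1), (4.2) and the Schwarz inequality, the observable of Theorem 2.2 is a local term of bounded norm at the site nearest to $x$. So Theorem 2.2 follows from Theorem 3.2(ii). ∎

## 5 Fractional quantization of the Hall conductance

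We prove Theorem 2.3. For large $M$ we have $|\alpha{\bf b}|\le C/r\le\varepsilon_0g/2$. So Theorems 2.1 and 2.2 apply for every $\alpha\in[0,2\pi]$.

Write $\Delta\langle\cdot\rangle$ for the change of an expectation between flux $0$ and flux $\alpha$. Let $\mathcal C_\pm$ be the caps of radius $2r$ about the poles, and let $\mathcal N(\mathcal C_\pm)$ count the electrons in them.

**Step 1: the flux is invisible outside the caps.** Let $x\notin\mathcal C_+\cup\mathcal C_-$. On the ball of radius $r$ about $x$ we have ${\bf b}=d\varphi/2\pi$, for a branch of $\varphi$ that is bounded by $2\pi$. Choose a cutoff $\vartheta$ supported in this ball, equal to one on the ball of radius $r/2$, with $|\nabla\vartheta|\le C/r$.

A gauge transformation replaces ${\bf b}$ by ${\bf b}-d(\vartheta\varphi)/2\pi$. This potential is still $O(1/r)$, and it vanishes within distance $r/2$ of $x$. By Theorem 2.2, the density and the gauge-invariant current, integrated over a cell near $x$, change by $O(r^{-12})=O(R^{-3})$.

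There are $O(R^2)$ cells, and the total particle number is fixed. Therefore
$$
T_\alpha=\Delta\langle\mathcal N(\mathcal C_+)\rangle+O(R^{-1})=-\Delta\langle\mathcal N(\mathcal C_-)\rangle+O(R^{-1}).\tag{5.1}
$$

**Step 2: the disorder can be removed.** Let $(W',{\bf A}')$ equal $(W,{\bf A})$ on the northern hemisphere and vanish on the southern one. The first formula in (5.1) and Theorem 2.2 give $T_\alpha(W,{\bf A})=T_\alpha(W',{\bf A}')+O(R^{-1})$. The second formula gives $T_\alpha(W',{\bf A}')=T_\alpha(0,0)+O(R^{-1})$.

**Step 3: the clean system.** The Hamiltonian $H(0,\alpha{\bf b})$ commutes with rotations about the polar axis. With $\boldsymbol\xi=\partial_\varphi$, their generator is
$$
\mathcal J=\sum_j\Big[\boldsymbol\xi\cdot\boldsymbol\pi_j+\frac M2\cos\theta_j\Big].
$$
The ground state is simple and continuous in $\alpha$, and $\mathcal J$ has a discrete set of eigenvalues. Hence $\Delta\langle\mathcal J\rangle=0$. Since $\boldsymbol\xi\cdot{\bf b}=\zeta/2\pi$, this reads
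$$
\frac M2\,\Delta\Big\langle\sum_j\cos\theta_j\Big\rangle=\frac\alpha{2\pi}\Big\langle\sum_j\zeta(\theta_j)\Big\rangle_{0,\alpha{\bf b}}-\Delta\Big\langle\sum_j\boldsymbol\xi\cdot(\boldsymbol\pi_j+\alpha{\bf b})\Big\rangle.\tag{5.2}
$$
We estimate the three expectations.

- In the last term, $|\boldsymbol\xi|\le Cr$ on the caps, which contribute $O(r^3)$. By Step 1, the remaining cells contribute $O(R\cdot R^2\cdot R^{-3})=O(1)$.
- The first expectation on the right equals $N_\nu+O(r^2)$.
- On the caps, $\cos\theta=\pm1+O(r^2/R^2)$. By Step 1 and (5.1), the left side equals $M[T_\alpha+O(r^4/R^2)+O(R^{-1})]$.

Dividing by $M=2R^2$ and using $r=R^{1/4}$, we obtain
$$
T_\alpha(0,0)=\frac{\alpha N_\nu}{2\pi M}+O(R^{-1})=\frac{\nu\alpha}{2\pi}+O(R^{-1}).\qquad∎
$$

## A Proof of Proposition 3.4

For $X\subset\Lambda$, let $\mathbb E_X$ denote the expectation in the vacuum of the high modes outside $X$, and put $\mathbb E=\mathbb E_\emptyset$. These maps are contractions for $\|\cdot\|_{\rm f}$.

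Let $\phi$ be a smooth real function with $|\phi^{(j)}(E)|\le C_j(1+|E|)^{-1-j}$. All its derivatives belong to $L^2$. Hence $\phi(E)=\int\hat\phi(t)e^{itE}dt$, with $t^n\hat\phi\in L^1$ for all $n$. Define
$$
\mathcal I_\phi(A)=\int\hat\phi(t)\,e^{itH_0}Ae^{-itH_0}dt,\qquad\text{so that}\qquad\mathcal I_\phi(A)\Omega=\phi(H_0)A\Omega .
$$

Let $A\in\mathcal A_{B(x,r)}$. The operator $k$ is on-site and commutes with $H^{\rm lo}$. By the Lieb–Robinson bound for $H^{\rm lo}$ [23], keeping only the terms of $H^{\rm lo}$ inside $B(x,r+\rho)$ changes $e^{itH_0}Ae^{-itH_0}$ by at most $Cr^2\|A\|e^{C|t|-\rho/C}$. The high modes are spectators in this bound.

The same truncation therefore changes $\mathcal I_\phi(A)$ by at most $\eta(r,\rho)\|A\|$. It also changes $[H^{\rm lo},A]$, whose norm is at most $Cr^2\|A\|$, by at most $\eta(r,\rho)\|A\|$. These operations introduce no new high modes, and they commute with multiplication by $L_Z$ and $p_Z$.

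**Lemma A.1.** *Let $0\le T\in\mathcal A^{\rm lo}_{B(x,r)}$. There is a projection $\Pi\in\mathcal A^{\rm lo}_{B(x,r+\rho)}$ such that*
$$
\|(1-\Pi)\Omega\|\le\eta(r,\rho),\qquad\|\Pi T\Pi\|\le\omega(T)+\eta(r,\rho)\|T\|.
$$

*Proof.* Let $\|T\|=1$. Take $\phi$ even, with $\phi(E)=1/|E|$ for $|E|\ge\kappa_0$. The operator
$$
\tfrac12\big[T-\omega(T)-\mathcal I_\phi([H^{\rm lo},T])\big]
$$
annihilates $\Omega$, and its last term is anti-self-adjoint. Truncate the commutator at radius $r+\rho/2$ and the dynamics at radius $r+\rho$. This gives $F\in\mathcal A^{\rm lo}_{B(x,r+\rho)}$ with
$$
F+F^*=T-\omega(T),\qquad b:=\|F\Omega\|\le\eta(r,\rho).
$$
Let $\Pi$ be the spectral projection of $F^*F$ onto $[0,b]$. Then $\|(1-\Pi)\Omega\|\le\sqrt b$ and $\|\Pi(T-\omega(T))\Pi\|\le2\|F\Pi\|\le2\sqrt b$. ∎

*Proof of Proposition 3.4.* Write $B=B(x,r)$ and $\eta=\eta(r,\rho)$. Take $\phi$ odd, with $\phi(E)=1/E$ for $|E|\ge\kappa_0$. Put $A=L_B^{-2}(1-p_B)Gp_B$, so that $\|L_BA\|\le1$. We have
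$$
G\Omega=\mathbb E(G)\Omega+(1+k)A\Omega,\qquad(1+k)A\Omega=H_0A\Omega+(A-[H^{\rm lo},A])\Omega .
$$
Consequently
$$
u=A\Omega+H_0^{-1}Q\big(\mathbb E(G)+A-[H^{\rm lo},A]\big)\Omega,\qquad\|H^{\rm lo}u\|\le Cr^2.\tag{A.1}
$$

Let $A_1=A+\mathcal I_\phi(A-[H^{\rm lo},A])$. Since $A_1=(1-p_B)A_1p_B$, we have $A_1^*\Omega=0$. So the anti-self-adjoint operator $\mathcal I_\phi(\mathbb E(G))+A_1-A_1^*$ maps $\Omega$ to $u$.

Truncation gives $D_0=-D_0^*\in\mathcal A_{B(x,r+2\rho)}$, which involves high modes only in $B$ and satisfies
$$
\|L_BD_0\|\le Cr^2,\qquad\|L(D_0\Omega-u)\|\le\eta .
$$
Apply Lemma A.1 to $T=\mathbb E(D_0^*L_B^2D_0)$. Put $\hat\Pi=\Pi p_B$ and
$$
D=D_0-(1-\hat\Pi)D_0(1-\hat\Pi)=D_0\hat\Pi+\hat\Pi D_0(1-\hat\Pi).
$$
We have $\|L_BD_0\hat\Pi\|^2=\|\Pi T\Pi\|\le\|LD_0\Omega\|^2+\eta$, and $L_B\hat\Pi=\hat\Pi$. Thus
$$
\|D\|_+\le\|L_BD\|\le2\|L_BD_0\hat\Pi\|\le2\|Lu\|+\eta\le C\|H_0^{1/2}u\|+\eta .
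$$

Since $\|(1-\hat\Pi)\Omega\|\le\eta$, the vector $u'=D\Omega-u$ satisfies $\|Lu'\|\le\eta$. By (A.1) and $H^{\rm lo}D\Omega=[H^{\rm lo},D]\Omega$, it also satisfies $\|H^{\rm lo}u'\|\le C(r+\rho)^4$. Hence
$$
\|H_0^{1/2}u'\|^2\le\|Lu'\|^2+\|u'\|\|H^{\rm lo}u'\|\le\eta.\qquad∎
$$

## B Proof of Proposition 3.3

We use the inequality $\|F^{1/2}-F'^{1/2}\|\le\|F-F'\|^{1/2}$ for positive operators.

**Lemma B.1.** *Let $0\le F_x\in\mathcal A^{\rm lo}_\Lambda$, with $\|F_x\|_{x,2p}\le1$ and $\omega(F_x)\le\delta$ for $x\in Y$. Then $\sum_{x\in Y}F_x\le CH^{\rm lo}+C\delta|Y|$.*

*Proof.* We may assume $0<\delta\le1$. Fix $x$, and put $X=F_x^{1/2}$ and $\tau_j=2^{-pj}$. Square roots of positive local approximants of $F_x$ give $X_j\in\mathcal A^{\rm lo}_{B(x,2^j)}$ with $\|X-X_j\|\le C\tau_j$.

Let $j_0$ be the first index with $\tau_{j_0}\le\sqrt\delta$. Define
$$
A_{j_0}=X_{j_0},\qquad A_{j+1}=A_j(1-\Pi_j)+X_{j+1}-X_j,
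$$
where $\Pi_j$ is given by Lemma A.1 for $T=A_j^*A_j$ and $r=\rho=2^j$. Then $A_j\in\mathcal A^{\rm lo}_{B(x,2^j)}$ and $\|A_j\|\le C$.

The first estimate of Lemma A.1 gives $\|A_j\Omega\|\le C\tau_j$. The second then gives $\|A_j\Pi_j\|\le C\tau_j$. Hence $X'=\sum_{j\ge j_0}A_j\Pi_j$ satisfies
$$
\|X'\|\le C\sqrt\delta,\qquad\|X'\|_{x,p}\le C.
$$
By telescoping, $X-X'=\lim_jA_j$, and this operator annihilates $\Omega$. Finally,
$$
F_x\le2(X-X')^*(X-X')+2\|X'\|^2,
$$
and Assumption 3.1(b) applies to the first term. ∎

*Proof of Proposition 3.3.* By scaling, let $\epsilon=1$. Fix $y$, and put $B_j=B(y,2^j)$ and $\tau_j=C2^{-4pj}$. Decompose $\Phi_y=\sum_{j\ge0}T_j$, where
$$
T_0=\mathbb E_{B_0}(\Phi_y),\qquad T_j=\mathbb E_{B_j}(\Phi_y)-\mathbb E_{B_{j-1}}(\Phi_y)\quad(j\ge1).
$$
Forms supported in $B_{j-1}$ cancel in $T_j$. Hence $\tilde T_j=L_{B_j}^{-1}T_jL_{B_j}^{-1}$ has norm at most $\tau_j$.

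The vector $T_j\Omega$ is the image of $\Phi_y\Omega$ under a projection that commutes with $L$. Therefore $\|\tilde T_j\Omega\|\le\delta$. Put $F_j=\mathbb E(\tilde T_j^2)$. Then
$$
\|F_j\|\le\tau_j^2,\qquad\omega(F_j)\le\delta^2,\qquad|\mathbb E(\tilde T_j)|\le F_j^{1/2}.
$$

For a vector $\Theta$ in the form domain, write $L_{B_j}\Theta=p_{B_j}\Theta+\Theta'$. Since $k_{B_j}\ge1-p_{B_j}$, we have $\|\Theta'\|^2\le2\langle\Theta,k_{B_j}\Theta\rangle$. Moreover,
$$
2|\langle\Theta',\tilde T_jp_{B_j}\Theta\rangle|\le\tau_j\|\Theta'\|^2+\tau_j^{-1}\langle\Theta,F_j\Theta\rangle\le\tau_j\|\Theta'\|^2+\langle\Theta,F_j^{1/2}\Theta\rangle .
$$
Adding the two diagonal blocks gives
$$
\pm T_j\le4\tau_jk_{B_j}+2F_j^{1/2}.\tag{B.1}
$$
The first terms, summed over $j$ and $y$, are bounded by $Ck$.

It remains to treat $F=\sum_jF_j^{1/2}$. We have $\omega(F)\le\sum_j\min(\delta,\tau_j)\le C\sqrt\delta$. For $i\ge j$, discarding the forms of $\Phi_y$ with diameter above $2^i$ changes $F_j$ by at most $C\tau_i\tau_j$, and leaves a positive element of $\mathcal A^{\rm lo}_{B_i}$. Thus ${\rm dist}(F,\mathcal A^{\rm lo}_{B_i})\le C\sqrt{\tau_i}$, that is, $\|F\|_{y,2p}\le C$. Lemma B.1 completes the proof. ∎

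## C The relative bound for the reference Hamiltonian

We verify Assumption 3.1(b).

**Physical operators.** We claim that there are $p\ge6$ and $C$ such that
$$
\sum_xA_x\le C\,\mathcal G\tag{C.1}
$$
for all positive number-conserving $A_x$ on $\mathcal F(P\mathfrak h)$ with $A_x\Omega_{\rm L}=0$ and $|A_x|_{x,p}\le1$.

Suppose not. Then for each $p$ there is a family, on some sphere, that violates (C.1) with $C=p$. Every norm $|\cdot|_{x,l}$ is finite on each family, and is at most one on the families with $p\ge l$. So the whole sequence satisfies uniform bounds $|A_x|_{x,l}\le C_l$. This contradicts Theorem 2.4(ii) and (4.3).

**Unphysical modes.** For $A\in\mathcal A^{\rm lo}_\Lambda$, put
$$
|A|_x=\|A\|+\sup_y\,(1+d(x,y))^p\big(\|[A,c_y]\|+\|[A,c_y^*]\|\big)\le C\|A\|_{x,p}.
$$
Let $C_*$ be the best constant in $\sum_xA_x\le C_*H^{\rm lo}$ for positive $A_x$ with $A_x\Omega=0$ and $|A_x|_x\le1$. It is finite because $\Lambda$ is finite and $H^{\rm lo}$ has a gap. We bound it by a quadratic inequality, a device borrowed from [10].

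Put $u_y=\sum_{y'}(1-\mathcal P_0)_{yy'}c_{y'}$, so that $\sum_yu_y^*u_y=\mathcal N_{\rm u}$. Introduce auxiliary fermions $d_y$, and let $\mathbb E'$ be the expectation in their vacuum. Define
$$
\mathcal T=\sum_y(d_y^*u_y-u_y^*d_y),\qquad A_x(\theta)=e^{\theta\mathcal T}A_xe^{-\theta\mathcal T}.
$$
This rotates the unphysical modes into auxiliary ones, by a one-particle matrix with exponential decay. Hence the commutators of $A_x(\theta)$ with $c_y,d_y$ and their adjoints are $O((1+d(x,y))^{-p})$.

The operator $\hat A_x=\mathbb E'(A_x(\pi/2))$ is positive, acts only on the physical modes, and annihilates $\Omega$. By (4.1), it has $|\hat A_x|_{x,p}\le C$. So (C.1) applies to it.

Take any state with the auxiliary modes empty, and put $Y_{xy}=[d_y,A_x(\theta)]$. Then
$$
\frac d{d\theta}\langle A_x(\theta)\rangle=-2\,{\rm Re}\sum_y\langle u_y^*Y_{xy}\rangle .
$$
Each $Y_{xy}$ annihilates $\Omega$. Its norm is $O((1+d(x,y))^{-p})$, and its anticommutators with $c_{y'}$ and $c_{y'}^*$ are $O((1+d(x,y'))^{-p})$. Since $p\ge6$, the positive operator
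$$
A'_x=\sum_y(1+d(x,y))^3\,\mathbb E'(Y_{xy}^*Y_{xy})
$$
annihilates $\Omega$ and has $|A'_x|_x\le C$. The Schwarz inequality now gives
$$
\sum_x\Big|\frac d{d\theta}\langle A_x(\theta)\rangle\Big|\le C\langle\mathcal N_{\rm u}\rangle^{1/2}\Big\langle\sum_xA'_x\Big\rangle^{1/2}\le C\sqrt{C_*}\,\langle H^{\rm lo}\rangle .
$$
Integrating over $\theta\in[0,\pi/2]$ yields $C_*\le C+C\sqrt{C_*}$. Hence $C_*\le C$. ∎

## D Proof of Proposition 4.2

Write each term of $V$ as an integral over the position $z$ of one electron, and assign the region $z\in\Delta_y$ to $V_y$. By (4.1), (4.2) and the Schwarz inequality, the one-body terms obey the stated bound. It remains to treat the interaction.

**Local exclusion.** Consider a geodesic ball of radius $2\rho\le2$. In a gauge with bounded vector potential, the Neumann form $1+\boldsymbol\pi^2$ dominates a multiple of the Neumann Laplacian. Its $j$-th eigenvalue is therefore at least $c(j-1)\rho^{-2}$. As in [24], the number $n$ of fermions in the ball satisfies
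$$
n(n-1)\le C\rho^2\,d\Gamma(1+\boldsymbol\pi^2),
$$
with the Neumann form on that ball. In particular, $n_x^2\le Cd\Gamma(t_x)$.

Cover $\Delta_y$ by such balls, with bounded overlap, so that every pair with $z\in\Delta_y$ and $d(z,z')\le\rho$ lies in one of them. By (2.2),
$$
w(r)\le C\lambda a^{-2}\sum_{j\in\mathbb Z}m_j1_{r\le2^ja},\qquad\sum_j4^jm_j<\infty .
$$
Hence, for a canonical fermion field $\psi$,
$$
\int_{\Delta_y}dz\int_{d(z,z')\le1}dz'\,w\,\|\psi(z)\psi(z')\Theta\|^2\le C\lambda\int_{\mathcal U_y}\big(\|\psi\Theta\|^2+\|\boldsymbol\pi\psi\Theta\|^2\big).\tag{D.1}
$$
The same inequality holds for the field associated with any map of norm at most $C$ into $L^2(\mathcal U_y)$. To see this, rescale the map and dilate it to an isometry; the added modes are spectators.

**Pairs at distance at most one.** Let $\sigma_y$ be the measure $(2g)^{-1}w\,dz\,dz'$ on $\{z\in\Delta_y,\ d(z,z')\le1\}$. The corresponding part of the interaction, divided by $g$, is $\|\psi(z)\psi(z')\Theta\|^2_{L^2(\sigma_y)}$.

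Write $\psi^{\rm lo}=\sum_x\psi^{\rm lo}_x$. Let $\xi$ be the unit direction from $z$ to $z'$, and identify the fibers by parallel transport. Since $\psi^{\rm lo}(z)^2=0$, we decompose
$$
\psi(z)\psi(z')=\mathcal B+\mathcal R,\qquad\mathcal B=d(z,z')\,\psi^{\rm lo}(z)\nabla_\xi\psi^{\rm lo}(z).
$$
Both parts are sums of pieces supported on pairs $\{x,x'\}$. With $\epsilon_{xx'}=e^{-d(x,y)-d(x',y)}$, we claim
$$
\|\mathcal B_{xx'}\Theta\|_{L^2(\sigma_y)}\le C\epsilon_{xx'}\|\Theta\|,\qquad
\|\mathcal R_{xx'}\Theta\|_{L^2(\sigma_y)}\le C(a+\sqrt\lambda)\epsilon_{xx'}\|L_{\{x,x'\}}\Theta\|.\tag{D.2}
$$
The first bound follows from (4.1) and $\int d^2\,d\sigma_y\le C$. The remainder $\mathcal R$ has three kinds of pieces.

1. *Two low fields.* This is the second-order Taylor remainder. Use (4.1) and $\int d^4\,d\sigma_y\le Ca^2$.
2. *One low and one high field.* The low field is bounded, and $\int w\le C\lambda$. By (4.2), the squared norm is at most $C\lambda\epsilon_{xx'}^2g^{-1}\langle n_x+n_{x'}\rangle$, and $g^{-1}n_x\le k_x$.
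3. *Two high fields.* For $x\ne x'$, group the terms as $\psi_x^{\rm hi}(z)\psi^{\rm hi}_{x'}(z')+\psi_{x'}^{\rm hi}(z)\psi^{\rm hi}_x(z')$. This equals
$$
\tfrac12\epsilon_{xx'}\big[\psi_+(z)\psi_+(z')-\psi_-(z)\psi_-(z')\big],\qquad\psi_\pm=e^{d(x,y)}\psi_x^{\rm hi}\pm e^{d(x',y)}\psi^{\rm hi}_{x'}.
$$
By (4.2), the inequality (D.1) applies to $\psi_\pm$. After division by $g$, its right side is at most $C\lambda\langle k_x+k_{x'}\rangle$. For $x=x'$, apply (D.1) directly.

This proves (D.2). The terms $\mathcal B^*\mathcal R+\mathcal R^*\mathcal B+\mathcal R^*\mathcal R$ are therefore sums of forms on sets $\{y,x_1,\dots,x_4\}$, with norms at most $C(a+\sqrt\lambda)\prod_ie^{-d(x_i,y)}$.

For the main term, $\psi^{\rm lo}(z)=\sqrt\varrho\,c_0(z)$ and $\nabla_\xi\psi^{\rm lo}(z)=\sqrt{\varrho/2}\,c_1(z)$, up to phases. Also,
$$
\int_{d(z,z')\le1}w\,d^2\,dz'=16\pi g\,[1+O(a)+O(1/M)].
$$
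By (2.4),
$$
\sum_y\int\mathcal B^*\mathcal B\,d\sigma_y=[1+O(a)+O(1/M)]\,H_{\rm ps},
$$
where the bracket is a scalar. Subtracting $H_{\rm ps}$ leaves local terms of norm $O(a+1/M)$.

**Pairs at distance greater than one.** For $r\ge1$ and $a\le1/20$ we have $w(r)\le Cga\,e^{-10r}$. Let $\psi_x$ stand for either $\psi_x^{\rm lo}$ or $\psi_x^{\rm hi}$. By (4.1) and (4.2),
$$
\int_{\Delta_y}\int_{\Delta_{y'}}\|\psi_x(z)\psi_{x'}(z')\Theta\|^2\le Ce^{-2d(x,y)-2d(x',y')}\langle(1+n_x)(1+n_{x'})\rangle .
$$
The last expectation is at most $C\|L_{\{x,x'\}}\Theta\|^2$, because $n_x^2\le Ck_x$. Summing over $y'$ gives forms with norms at most $Ca\prod_ie^{-d(x_i,y)}$.

All these bounds are summable against $e^{2\kappa_0n_1(Z)}$ when $C_0$ is large. ∎
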